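\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cC}{\mathcal C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mL}{\mathbb L}
\newcommand{\mP}{\mathbb P}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\ac}{\alpha_{\rm c}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\bx}[4]{\langle #1,#2;\,#3,#4\rangle}

\title{The crossover for long-range oriented percolation\\
in one dimension lies beyond $\alpha=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the bond probabilities of oriented percolation on $\mZ^d\times\mZ_+$ decay like $|x|^{-d-\alpha}$. In high dimensions the tail stops affecting the critical exponents at $\alpha=2$, where the variance becomes finite. Field theory predicts that in low dimensions it remains relevant for some $\alpha>2$. We prove this for $d=1$. There is a number $\ac>2$, equal to the value given by Sak's criterion, such that no long-range model with $\alpha<\ac$ has the critical exponents of the nearest-neighbor model. No small parameter is needed. The main step is the strict inequality $\gamma>2\nu_\perp$ for nearest-neighbor oriented percolation in $1+1$ dimensions, proved in a form that does not assume that exponents exist. It comes from an exact renewal equation for the two-point function whose correction term has a definite sign.
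\end{abstract}

\section{Introduction}
A symmetric random walk whose step distribution decays like $|x|^{-d-\alpha}$ is diffusive as soon as $\alpha>2$. Chen and Sakai \cite{CS1,CS2} proved that spread-out oriented percolation has the same threshold in dimensions $d>2(\alpha\wedge2)$: its critical exponents and the index of its limit distribution depend on $\alpha$ only through $\alpha\wedge2$. Where the crossover from long-range to short-range behavior lies in low dimensions is an older question. For spin systems, Fisher, Ma and Nickel \cite{FMN} placed it at $\alpha=2$. Sak \cite{Sak} argued that the susceptibility and correlation-length exponents obey $\gamma=\alpha\nu$ throughout the long-range regime, and that this regime ends when $\alpha$ reaches the short-range value of $\gamma/\nu$.

For oriented percolation, Janssen, Oerding, van Wijland and Hilhorst \cite{JOWH} derived the corresponding law by a renormalization-group calculation (see also \cite{JS}). Numerical values of the short-range exponents then put the crossover at $\alpha=2.0766(2)$ for $d=1$ \cite{HH}. So a step distribution with finite variance should be able to change the universality class. The simulations in \cite{HH} were not accurate enough to test this, and for unoriented models the possibility of a crossover above $2$ has recently been disputed \cite{LCFD,OnSak}. Hutchcroft \cite{H25} has developed a rigorous theory of unoriented percolation inside the long-range regime, but it does not locate the end of that regime for $d\ge2$.

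In this paper, we prove that the crossover for one-dimensional oriented percolation lies strictly above $2$. We show that, at criticality, the susceptibility of the nearest-neighbor model is at least the correlation length to the power $2+\epsilon$. For a long-range model it is at most the correlation length to the power $\alpha$. We know of no earlier proof, for any model, of a crossover above $2$.

The first of these bounds is the main point. It is the reverse of an infrared bound, and it concerns a model for which no convergent expansion is available at criticality. Its proof rests on planarity, which allows the lace expansion to be replaced by a single nonnegative kernel. This gives a sum rule for the second moment of the kernel. We then use the box-crossing property of Duminil-Copin, Tassion and Teixeira \cite{DTT} to show that each scale uses up a fixed fraction of what the smaller scales have left of this sum rule.

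\subsection{Model}
Let $D$ be a symmetric probability distribution on $\mZ^d$, and let $0\le p\le\|D\|_\infty^{-1}$. The bonds $((x,n),(y,n+1))$ are occupied independently, with probability $pD(y-x)$. It is convenient to allow all times $n\in\mZ$. We write sites as $u=(x_u,t_u)$, put $o=(0,0)$, and write $u\to v$ if $u=v$ or an occupied oriented path leads from $u$ to $v$. We consider two choices of $D$.
\begin{itemize}
\item The \emph{nearest-neighbor model} has $d=1$ and $D(\pm1)=\frac12$. It lives on the lattice $\mL=\{(x,n)\in\mZ^2:x+n\text{ even}\}$, and each bond is occupied with probability $p/2$.
\item A \emph{long-range model of index $\alpha>0$} has, for some $\ell<\infty$,
\begin{align}\label{eq:tail}
D(x)\asymp|x|^{-d-\alpha}\qquad(|x|\ge\ell).
\end{align}
\end{itemize}
Here $\asymp$ means that the ratio of the two sides lies between two positive constants. Condition \eqref{eq:tail} covers the models of \cite{CS1} for every value of their spread-out parameter. It also covers the nearest-neighbor model with an arbitrarily weak tail added.

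Let $\cC_n=\{x:o\to(x,n)\}$, and define
\begin{align}
\varphi_p(x,n)=\mP_p(o\to(x,n)),&&Z_p(n)=\mE_p|\cC_n|,&&
\hat\varphi_p(k,m)=\sum_{x,n}\varphi_p(x,n)e^{ik\cdot x}m^n.
\end{align}
The susceptibility and the correlation length of order $r>0$ are
\begin{align}
\chi_p(m)=\sum_{n\ge0}Z_p(n)m^n,&&
\xi_p^{(r)}(m)=\bigg(\frac1{\chi_p(m)}\sum_{x,n}|x|^r\varphi_p(x,n)m^n\bigg)^{1/r}.
\end{align}
For a long-range model we take $r<\alpha$. Since $Z_p$ is submultiplicative, $\chi_p(m)$ is finite exactly when $m<m_p=(\inf_nZ_p(n)^{1/n})^{-1}$. The critical point $\pc=\sup\{p:\chi_p(1)<\infty\}$ is at least $1$, satisfies $\chi_{\pc}(1)=\infty$ \cite{AN}, and is also the threshold for positivity of the survival probability $\Theta_p$ \cite{AB}. Retaining each occupied bond independently with probability $p'/p$ shows that
\begin{align}\label{eq:thin}
(p'/p)^n\varphi_p(x,n)\le\varphi_{p'}(x,n)\le\varphi_p(x,n)\qquad(p'\le p).
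\end{align}
In particular, $m_{\pc}=1$.

A moment such as $\xi^{(2)}_p$ might be inflated by rare long bonds that have no effect on typical clusters. We therefore also use a correlation length of median type. Let $\cC_n^\rho$ be the set of $x$ such that $o\to(x,n)$ inside the strip $\{|y|\le\rho\}\times\mZ$. For $m<m_p$, let $\rho_p(m)$ be the least integer $\rho\ge1$ such that, for some $T$,
\begin{align}\label{eq:rho}
\mE_p\bigg[\sum_{n=0}^T|\cC^\rho_n|\,m^n\ ;\ \sum_{n=0}^T|\cC^\rho_n|^2\le\rho^d\chi_p(m)\bigg]\ge\frac12\chi_p(m).
\end{align}
This is finite by dominated convergence. In words, half of the susceptibility comes from clusters in a strip of width $\rho$ that are not abnormally dense. To see why $\rho^d\chi$ is the natural cutoff, let $\theta$ be the probability of surviving for time $T$. Hyperscaling predicts that a surviving cluster has about $\rho^d\theta$ sites at each time and that $\chi\approx T\rho^d\theta^2$, so the sum of squares should be about $\rho^d\chi$. For the critical nearest-neighbor model we prove that $\rho$ and all the $\xi^{(r)}$ are comparable.

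Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on $D$ and $r$, but not on $p$, $m$ or $n$.

\subsection{Main results}
Our main result compares the two kinds of model, each at its own critical point.

\begin{theorem}\label{thm:cross}
Let $d=1$. For the nearest-neighbor model, define
\begin{align}
\ac=\liminf_{m\uparrow1}\frac{\log\chi_{\pc}(m)}{\log\rho_{\pc}(m)}.
\end{align}
\begin{enumerate}[(i)]
\item We have $2<\ac<\infty$. The value of $\ac$ is unchanged if $\rho_{\pc}$ is replaced by $\xi^{(r)}_{\pc}$, for any $r>0$.
\item Every long-range model of index $\alpha$ satisfies
\begin{align}
\limsup_{m\uparrow1}\frac{\log\chi_{\pc}(m)}{\log\rho_{\pc}(m)}\le\alpha,
&&\text{and, if $\alpha>2$,}&&
\limsup_{m\uparrow1}\frac{\log\chi_{\pc}(m)}{\log\xi^{(2)}_{\pc}(m)}\le\alpha+\frac{\alpha-2}3.
\end{align}
\end{enumerate}
\end{theorem}

Thus no long-range model with $\alpha<\ac$ has the critical exponents of the nearest-neighbor model, although $D$ has finite variance when $\alpha>2$. For $2<\alpha<2+\frac34(\ac-2)$ the difference already appears in the susceptibility and the usual second-moment correlation length.

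Suppose that the nearest-neighbor exponents exist, so that $Z_{\pc}(n)\approx n^\eta$ and distances at time $n$ are of order $n^{1/z}$. Then $\ac=z(1+\eta)$. Scaling theory identifies this with $\gamma/\nu_\perp$, so $\ac$ is Sak's value, estimated at $2.0766$ in \cite{HH}.

Theorem~\ref{thm:cross} follows from two results that also hold away from $\pc$. The first concerns the nearest-neighbor model.

\begin{theorem}\label{thm:nn}
The nearest-neighbor model has the following properties.
\begin{enumerate}[(i)]
\item For all $p\in(0,2]$, $m\in(0,m_p)$ and $k\in[-\pi,\pi]$,
\begin{align}\label{eq:reverse}
\hat\varphi_p(k,m)\ge\frac1{\chi_p(m)^{-1}+pm(1-\cos k)}.
\end{align}
\item There are $\epsilon>0$ and $C<\infty$ such that, for all $p\in[1,2]$ and $m\in[\frac12,1]$ with $m<m_p$,
\begin{align}\label{eq:gain}
\xi_p^{(2)}(m)^2\le C\big(|p-\pc|+1-m\big)^\epsilon\,\chi_p(m).
\end{align}
\item For every $r>0$, $\rho_{\pc}(m)\asymp\xi^{(r)}_{\pc}(m)$ as $m\uparrow1$.
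\end{enumerate}
\end{theorem}

For real $m$, \eqref{eq:reverse} has the form of the infrared bound of \cite{CS1} with the inequality reversed. In mean-field theory $(\xi^{(2)})^2/\chi$ is bounded away from zero, whereas by \eqref{eq:gain} it vanishes like a power. Define $\gamma$ and $\nu_\perp$, when they exist, by
\begin{align}
\chi_p(1)=(\pc-p)^{-\gamma+o(1)},&&\xi_p^{(2)}(1)=(\pc-p)^{-\nu_\perp+o(1)}&&(p\uparrow\pc).
\end{align}

\begin{corollary}\label{cor:exp}
For the nearest-neighbor model, $\gamma\ge2\nu_\perp+\epsilon$ if these exponents exist. Moreover, the speed $v_p$ of the right edge satisfies
\begin{align}\label{eq:speed}
p-\pc\le v_p\le C(p-\pc)^\epsilon\,\Theta_p^2\qquad(\pc<p\le2).
\end{align}
In particular, $\Theta_p\ge c(p-\pc)^{(1-\epsilon)/2}$.
\end{corollary}

The first inequality in \eqref{eq:speed} is due to Durrett \cite{D84}. The closest earlier work on exponent inequalities for this model is that of Durrett and Tanaka \cite{DT}, Sakai \cite{S02}, and Duminil-Copin, Tassion and Teixeira \cite{DTT}. Bounds relating $v_p$ to $\Theta_p$ are classical (see \cite{D84,DT}), and we claim no novelty for \eqref{eq:speed} with $\epsilon=0$. The crossover requires the gain of a power, and requires it for the two-point function at criticality.

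The second result concerns long-range models in any dimension.

\begin{theorem}\label{thm:lr}
Let $d\ge1$, consider a long-range model of index $\alpha$, and fix $r\in(0,\alpha)$. The following hold uniformly in $p\ge\frac12$ and $m\in[\frac12,1]$ with $m<m_p$:
\begin{enumerate}[(i)]
\item $\chi_p(m)\le C\rho_p(m)^\alpha$;
\item $\chi_p(m)\le C\big(1\vee\xi_p^{(r)}(m)\big)^{\alpha+d(\alpha-r)/(d+r)}$;
\item $\xi_p^{(r)}(m)\le C\chi_p(m)^{1/\alpha}$, provided $\alpha<1$.
\end{enumerate}
\end{theorem}

If $\gamma$ exists and the $\xi_p^{(r)}(1)$ with $r<\alpha$ have a common exponent $\nu_\perp$, then letting $r\uparrow\alpha$ gives $\gamma\le\alpha\nu_\perp$, with equality for $\alpha<1$. The proof makes Sak's heuristic rigorous by inserting one long bond between two clusters. Inequalities of this kind for unoriented percolation are due to Hutchcroft \cite{H22}, and in the direction of (iii) to B\"aumler and Berger \cite{BB}.

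We do not prove the whole of the predicted picture. It remains open that $\gamma=\alpha\nu_\perp$ for $1\le\alpha<\ac$, and that a long-range model with $\alpha>\ac$ has the nearest-neighbor exponents. A crossover above $2$ is also predicted for $d=2,3$, where our use of planarity has no counterpart.

\subsection{Organization}
Section~\ref{s:main} states four propositions and deduces the results above from them. Section~\ref{s:renewal} derives the renewal equation. Sections~\ref{s:cross} and \ref{s:rho} prove the estimates on the critical nearest-neighbor model, and Section~\ref{s:lr} proves the estimate on long-range models. The appendix puts the box-crossing property in the form we use.

\section{Proof of the main results}\label{s:main}
Sections~\ref{ss:renewal} and \ref{ss:critical} concern the nearest-neighbor model only.

\subsection{Renewal equation}\label{ss:renewal}
The \emph{parents} of $v\in\mL$ are the sites $v^\pm=(x_v\pm1,t_v-1)$. A \emph{common ancestor} is a site $u$ with $u\to v^-$ and $u\to v^+$. We call a common ancestor $u$ a \emph{fork of $v$} if there is no common ancestor $u'\ne u$ with $u\to u'$. This event depends only on the bonds between times $t_u$ and $t_v-1$. Define
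\begin{align}
\sigma_p(v)=(p/2)^2\,\mP_p(o\text{ is a fork of }v),&&q_p(x,n)=pD(x)\delta_{n,1},
\end{align}
with $\sigma_p=0$ off $\mL$. Thus $\sigma_p(v)$ is the probability that $o$ is a fork of $v$ and both bonds into $v$ are occupied. Geometrically, $o$ and $v$ are then the bottom and top of a face of the planar graph formed by the occupied paths from $o$ to $v$. The function $\sigma_p(x,n)$ is nonnegative, even in $x$, and zero unless $|x|\le n$ and $n\ge2$.

\begin{proposition}\label{prop:renewal}
For every $p\in[0,2]$, with $*$ denoting convolution in space-time,
\begin{align}\label{eq:renewal}
\varphi_p=\delta_o+\varphi_p*q_p-\varphi_p*\sigma_p.
\end{align}
\end{proposition}

We prove this in Section~\ref{s:renewal}. In the notation of \cite{CS1}, it says that the alternating lace-expansion series sums to $\hat\pi_p=1/(1+\hat\sigma_p)$.

\begin{proof}[Proof of Theorem~\ref{thm:nn}(i) assuming Proposition~\ref{prop:renewal}]
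By \eqref{eq:renewal}, $\sigma_p\le\varphi_p*\sigma_p\le\varphi_p*q_p$. Hence the transform $\hat\sigma_p(k,m)$ converges absolutely for $m<m_p$, as do its derivatives in $k$, and
\begin{align}\label{eq:fourier}
\frac1{\hat\varphi_p(k,m)}=1-pm\cos k+\hat\sigma_p(k,m).
\end{align}
The right side is real, continuous in $k$, never zero, and positive at $k=0$. So it is always positive, and \eqref{eq:reverse} follows from $\hat\sigma_p(k,m)\le\hat\sigma_p(0,m)$.
\end{proof}

We record two more consequences of \eqref{eq:fourier}. Comparing the coefficients of $k^2$ gives the sum rule
\begin{align}\label{eq:K}
K_p(m):=\frac{\xi_p^{(2)}(m)^2}{m\chi_p(m)}=p-\sum_{x,n}x^2\sigma_p(x,n)\,m^{n-1}\qquad(0<m<m_p).
\end{align}
Thus $0\le K_p(m)\le p$, and $K_p(m)$ is nonincreasing in $m$. Next, setting $k=0$ shows that $1/\chi_{\pc}(m)$ is convex in $m$. It equals $1$ at $m=0$ and tends to $0$ as $m\uparrow1$. Therefore
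\begin{align}\label{eq:convex}
(1-m)\chi_{\pc}(m)\text{ is nondecreasing on $[0,1)$ and is at least }1.
\end{align}

\subsection{Critical estimates for the nearest-neighbor model}\label{ss:critical}
From now on, a missing subscript $p$ means $p=\pc$ when we discuss the nearest-neighbor model. Let $V(a,b)$ be the probability that an occupied path inside $[0,a]\times[0,b]$ joins the bottom to the top. Let $H(a,b)$ be the probability that such a path joins the left side to the right side. By the box-crossing property \cite{DTT}, there is $c_0>0$ such that for every large even $n$ there is an even integer $w_n$ with
\begin{align}\label{eq:box}
H(3w_n,n)\wedge V(w_n,3n)\ge c_0,&&H(w_n,2n)\vee V(3w_n,n)\le1-c_0.
\end{align}
Moreover, $w_n\le n$ and $w_n\to\infty$; see Appendix~\ref{a:box}. Let $\theta_n$ be the probability that $o$ is connected inside $[-w_n,w_n]\times[0,n]$ to the top or to one of the two sides of this box. When $n$ is understood, we write $w=w_n$ and $\theta=\theta_n$.

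\begin{proposition}\label{prop:crit}
The following hold for all large even $n$.
\begin{enumerate}[(i)]
\item If $(x,t)\in\mL$, $0\le x\le w$ and $3n\le t\le4n$, then $\varphi(x,t)\ge c\theta^2$.
\item If $j\ge1$, $t\le jn$ and $|x|\ge2w$, then $\varphi(x,t)\le\theta^2(1-c_0^{2j})^{\lfloor|x|/w\rfloor-2}$.
\item $\displaystyle\sum_{x\ge w}\ \sum_{t=32n}^{48n}\sigma(x,t)\ge\frac c{nw\theta^2}$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{s:cross}. Combined with the sum rule, it determines the order of each quantity we need.

\begin{lemma}\label{lem:scale}
Let $r>0$. Uniformly in large even $n$ and in $m=e^{-a/n}$ with $a$ in a compact subset of $(0,\infty)$,
\begin{align}\label{eq:scale}
\chi(m)\asymp nw\theta^2,&&\xi^{(r)}(m)\asymp w,&&K(m)\asymp K(m)-K(\sqrt m)\asymp\frac w{n\theta^2}.
\end{align}
Also, $w_n\asymp w_{n'}$ and $\theta_n\asymp\theta_{n'}$ whenever $n\asymp n'$.
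\end{lemma}

\begin{proof}
Let $A=1+2(r+3)\log(1/c_0)$, and first let $a$ range over a compact subset of $[A,\infty)$. For $s\in\{2,r\}$, write $M_s=\sum_{x,t}|x|^s\varphi(x,t)m^t$. Proposition~\ref{prop:crit}(i) gives
\begin{align}\label{eq:lower}
\chi(m)\ge cnw\theta^2,&&M_s\ge cnw^{s+1}\theta^2.
\end{align}
For an upper bound, separate the terms with $|x|<2w$, and apply Proposition~\ref{prop:crit}(ii) on each time interval $((j-1)n,jn]$:
\begin{align}\label{eq:upper}
M_s\le(2w)^s\chi(m)+Cnw^{s+1}\theta^2\sum_{j\ge1}e^{-a(j-1)}c_0^{-2j(s+1)}\le Cw^s\chi(m).
\end{align}
The last step uses $a\ge A$ and \eqref{eq:lower}. In particular,
\begin{align}\label{eq:Kup}
K(m)\le\frac{Cw^2}{\chi(m)}\le\frac{Cw}{n\theta^2}.
\end{align}
On the other hand, \eqref{eq:K} and Proposition~\ref{prop:crit}(iii) give
\begin{align}\label{eq:Klow}
K(m)\ge K(m)-K(\sqrt m)=\sum_{x,t}x^2\sigma(x,t)\big(m^{(t-1)/2}-m^{t-1}\big)\ge\frac{cw}{n\theta^2}.
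\end{align}
So all the quantities in \eqref{eq:Kup} and \eqref{eq:Klow} are comparable. This proves the first and third statements in \eqref{eq:scale}, and the second then follows from \eqref{eq:lower} and \eqref{eq:upper}.

If $n\asymp n'$, we may apply what we have proved to $n$ and $n'$ with the same $m$. This gives $w_n\asymp w_{n'}$ and $\theta_n\asymp\theta_{n'}$. Finally, if $a<A$, replace $n$ by an even $n'\asymp n$ for which $an'/n\ge A$.
\end{proof}

\begin{proposition}\label{prop:rho}
Uniformly in large even $n$ and in $m=e^{-a/n}$ with $a\in[1,2]$, we have $\rho(m)\asymp w_n$.
\end{proposition}

We prove this in Section~\ref{s:rho}.

\begin{proof}[Proof of Theorem~\ref{thm:nn}(ii)--(iii) assuming Propositions~\ref{prop:renewal}, \ref{prop:crit} and \ref{prop:rho}]
Every $m$ close to $1$ has the form $e^{-a/n}$ with $n$ even and $a\in[1,2]$. So (iii) follows from Lemma~\ref{lem:scale} and Proposition~\ref{prop:rho}.

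By \eqref{eq:scale}, there is $c\in(0,1)$ such that $K(\sqrt m)\le(1-c)K(m)$ for all $m$ close to $1$. Iterating this, and using $K\le2$, gives an $\epsilon>0$ such that
\begin{align}\label{eq:Kdecay}
K_{\pc}(m)\le C(1-m)^\epsilon.
\end{align}
Now take $p$ and $m$ as in (ii), and let $\delta=|p-\pc|+1-m>0$. Since $K_p\le2$, we may assume that $\delta$ is small. We have $m\ge e^{-3\delta}$. By \eqref{eq:thin}, we also have $e^{-\delta t}\varphi_{\pc}(x,t)\le\varphi_p(x,t)\le e^{\delta t}\varphi_{\pc}(x,t)$. The monotonicity of $K_p$ therefore gives
\begin{align}
K_p(m)\le K_p(e^{-3\delta})\le\frac{e^{3\delta}\sum_{x,t}x^2\varphi_{\pc}(x,t)e^{-2\delta t}}{\chi_{\pc}(e^{-4\delta})^2}\le CK_{\pc}(e^{-2\delta})\le C\delta^\epsilon.
\end{align}
The third inequality uses $\chi_{\pc}(e^{-4\delta})\asymp\chi_{\pc}(e^{-2\delta})$, from Lemma~\ref{lem:scale}. This proves \eqref{eq:gain}.
\end{proof}

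\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The inequality between $\gamma$ and $\nu_\perp$ is \eqref{eq:gain} with $m=1$. Now let $p>\pc$. We use two results from \cite{D84}, written in our normalization: $v_p\ge p-\pc$, and $|\cC_n|/n\to v_p\Theta_p$ almost surely on survival. Since $|\cC_n|\le n+1$, the second gives $Z_p(n)\sim v_p\Theta_p^2n$.

By independence and time reversal, $\varphi_p(x,n)\le\mP_p(\cC_{\lfloor n/2\rfloor}\ne\emptyset)^2=\Theta_p^2+o(1)$, uniformly in $x$. Given this bound and the total mass, the second moment is smallest when the mass is packed around $0$. Sites have spacing $2$, so
\begin{align}
\sum_xx^2\varphi_p(x,n)\ge\big(\tfrac13v_p^3\Theta_p^2-o(1)\big)n^3.
\end{align}
Summing against $m^n$, we find $\liminf_{m\uparrow1}K_p(m)\ge2v_p/\Theta_p^2$. By \eqref{eq:gain}, the left side is at most $C(p-\pc)^\epsilon$.
\end{proof}

\subsection{Bounds for long-range models}
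Fix a long-range model, and take $r$, $p$ and $m$ as in Theorem~\ref{thm:lr}. In this subsection and in Section~\ref{s:lr}, we abbreviate
\begin{align}
\chi=\chi_p(m),&&\rho=\rho_p(m),&&R=1\vee\xi_p^{(r)}(m),&&G(x)=\sum_n\varphi_p(x,n)m^n.
\end{align}

\begin{proposition}\label{prop:tail}
There are $c>0$ and $C<\infty$ such that $G(x)\ge c\chi^2|x|^{-d-\alpha}$ in each of the following cases:
\begin{enumerate}[(i)]
\item $|x|\ge R_1:=C\max\{\rho,(\chi\rho^d)^{1/(d+\alpha)}\}$;
\item $|x|\ge R_2:=C\max\{R,(\chi R^{2d})^{1/(d+\alpha)}\}$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{s:lr}.

\begin{proof}[Proof of Theorem~\ref{thm:lr} assuming Proposition~\ref{prop:tail}]
Summing $G(x)$ over $|x|\ge R_1$ gives $\chi\ge c\chi^2R_1^{-\alpha}$. Whichever term attains the maximum in $R_1$, this yields $\chi\le C\rho^\alpha$, which is (i).

Summing $|x|^rG(x)$ over $|x|\ge R_2$ gives $R^r\ge c\chi R_2^{r-\alpha}$. If the first term attains the maximum in $R_2$, then $\chi\le CR^\alpha$. Otherwise,
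\begin{align}
\chi^{(d+r)/(d+\alpha)}\le CR^{\,r+2d(\alpha-r)/(d+\alpha)},
\end{align}
which rearranges to (ii).

For (iii), let $y\ge1$. The function $f(x)=|x|\wedge y$ is subadditive. So on the event $o\to(x,n)$, the value $f(x)$ is at most the sum of $f(x_v-x_u)$ over all occupied bonds $(u,v)$ with $o\to u$ and $v\to(x,n)$. As $\alpha<1$, this gives
\begin{align}
y\sum_{|x|\ge y}G(x)\le\sum_xf(x)G(x)\le pm\chi^2\sum_xf(x)D(x)\le C\chi^2y^{1-\alpha}.
\end{align}
Thus the probability measure $G/\chi$ gives $\{|x|\ge y\}$ mass at most $C\chi y^{-\alpha}$. Its $r$th moment is therefore at most $C\chi^{r/\alpha}$.
\end{proof}

\subsection{The crossover}
\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Part (ii) follows from Theorem~\ref{thm:lr} with $d=1$, since $\chi_{\pc}(m)\to\infty$ as $m\uparrow1$.

For (i), let $m=e^{-a/n}$ with $a\in[1,2]$. By Lemma~\ref{lem:scale} and Proposition~\ref{prop:rho}, all the correlation lengths are comparable to $w_n$, which tends to infinity. So they all define the same $\ac$. By \eqref{eq:Kdecay} and $w_n\le n$,
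\begin{align}
\chi(m)\ge cw_n^2n^\epsilon\ge cw_n^{2+\epsilon}.
\end{align}
Hence $\ac\ge2+\epsilon$.

Finally, fix an integer $k$ with $(1-c_0)^{3k}<c_0$. If $w_{kn}\le3w_n$, then \eqref{eq:box} would give $c_0\le V(w_{kn},3kn)\le V(3w_n,n)^{3k}<c_0$. So $w_{kn}>3w_n$ for all large even $n$, and $w_n$ grows at least like a power of $n$ along a geometric sequence. Since $\chi(m)\le(1-m)^{-2}$, we conclude that $\ac<\infty$.
\end{proof}

\section{Proof of Proposition~\ref{prop:renewal}}\label{s:renewal}
Planarity enters through the following fact. If one path in $\mL$ is weakly to the left of another at some time and weakly to its right at a later time, then the two share a site between these times. Indeed, the difference of their positions is even and changes by at most $2$ in each step.

\begin{lemma}\label{lem:fork}
If $z\to v^-$ and $z\to v^+$, then exactly one fork $u$ of $v$ satisfies $z\to u$.
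\end{lemma}

\begin{proof}
Among the common ancestors $u$ with $z\to u$, any one with the latest time is a fork. This gives existence.

Suppose that $u\ne u'$ are two such forks, with $t_u\le t_{u'}$. Since $u$ is a fork, $u\not\to u'$. Choose occupied paths $\gamma^\pm$ from $u$ to $v^\pm$. A site on both is a common ancestor, so they share only $u$. Hence $\gamma^-$ is strictly to the left of $\gamma^+$ after time $t_u$. The site $u'$ lies on neither path, which leaves three cases.

If $u'$ lies between the two paths, consider an occupied path from $z$ to $u'$. At time $t_u$ it is weakly to the left of both paths or weakly to the right of both. So it meets one of them by time $t_{u'}$, and $u\to u'$. This is a contradiction.

If $u'$ lies to the left of $\gamma^-$, then an occupied path from $u'$ to $v^+$ meets $\gamma^-$ at a site $u''$ with $t_{u''}>t_{u'}\ge t_u$. Then $u''$ is a common ancestor and $u\to u''$, although $u$ is a fork. The case in which $u'$ lies to the right of $\gamma^+$ is symmetric.
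\end{proof}

Now let $v\in\mL$ with $t_v\ge1$, and let $B^\pm$ be the event that the bond $(v^\pm,v)$ is occupied. Inclusion-exclusion over the two parents, followed by Lemma~\ref{lem:fork} with $z=o$, gives
\begin{align}
\ind{o\to v}=\sum_\pm\ind{o\to v^\pm}\mathbf 1_{B^\pm}-\mathbf 1_{B^-\cap B^+}\sum_u\ind{o\to u}\ind{u\text{ is a fork of }v}.
\end{align}
The event $\{o\to u\}$ depends on bonds before time $t_u$. The fork event depends on bonds between times $t_u$ and $t_v-1$, and $B^\pm$ on bonds of the last time step. Taking expectations therefore gives \eqref{eq:renewal} at $v$. At all other points \eqref{eq:renewal} is trivial. \qed

\section{Proof of Proposition~\ref{prop:crit}}\label{s:cross}
Throughout this section $p=\pc$. We write
\begin{align}
\bx{i}{i'}{j}{j'}=[iw,i'w]\times[jn,j'n].
\end{align}
Since $w$ and $n$ are even, \eqref{eq:box} applies to all translates of its boxes by vectors of $\mL$, and to horizontal crossings in either direction. We say that a box is \emph{linked} if it is crossed both from left to right and from right to left. By the Harris inequality, a translate of $\bx0301$ is linked with probability at least $c_0^2$.

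\begin{lemma}\label{lem:link}
If $\gamma$ and $\gamma'$ are occupied vertical crossings of a linked box, then the first site of $\gamma$ is connected to the last site of $\gamma'$.
\end{lemma}

\begin{proof}
This is clear if the two paths meet. Otherwise one lies strictly to the left of the other, and by symmetry we may assume that it is $\gamma$. A left-to-right crossing then meets $\gamma$ and afterwards meets $\gamma'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:crit}(i)}
Let $E$ be the intersection of the following three increasing events:
\begin{itemize}
\item $o$ is connected inside $\bx{-1}101$ to the top or the right side of this box;
\item $\bx0103$ has a vertical crossing $\gamma$;
\item $\bx{-1}201$ is linked.
\end{itemize}
The first has probability at least $\theta/2$ by symmetry, so $\mP(E)\ge c_0^3\theta/2$. On $E$, the origin is connected to the site of $\gamma$ at time $n$. Indeed, a path from $o$ to the right side meets $\gamma$ by time $n$, and Lemma~\ref{lem:link} applies to a path from $o$ to the top.

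Let $E'$ be the image of $E$ under the time reversal $(y,s)\mapsto(x+y,t-s)$. It has the same probability. On $E'$, the box $[x,x+w]\times[t-3n,t]$ has a vertical crossing $\gamma'$ whose site at time $t-n$ is connected to $(x,t)$.

Since $0\le x\le w$ and $3n\le t\le4n$, both $\gamma$ and $\gamma'$ cross $\bx{-1}212$ vertically, and $2n\le t-n$. If this box is linked as well, then $o\to(x,t)$ by Lemma~\ref{lem:link}. The Harris inequality gives $\varphi(x,t)\ge c_0^8\theta^2/4$. \qed

\subsection{Proof of Proposition~\ref{prop:crit}(ii)}
A left-to-right crossing of $\bx010j$ either stays in a box $\bx01i{i+2}$ or crosses a box $\bx01i{i+1}$ vertically, for some $0\le i<j$. By \eqref{eq:box} and the Harris inequality for decreasing events,
\begin{align}\label{eq:Hj}
H(w,jn)\le1-c_0^{2j}.
\end{align}
By symmetry, let $x\ge2w$. An occupied path from $o$ to $(x,t)$ has the following three properties. It joins $o$ to the top or a side of $\bx{-1}101$. It joins the bottom or a side of $[x-w,x+w]\times[t-n,t]$ to $(x,t)$. It crosses $\bx i{i+1}0j$ from left to right for each $1\le i\le\lfloor x/w\rfloor-2$. These events depend on disjoint sets of bonds, and the first two have probability $\theta$ each. The bound now follows from \eqref{eq:Hj}. \qed

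\subsection{Proof of Proposition~\ref{prop:crit}(iii)}
We construct a large slanted face by surrounding a barrier with an occupied loop.

Call $(i,j)\in\mZ^2$ \emph{good} if $\bx i{i+1}j{j+2}$ is crossed vertically and $\bx{i-1}{i+2}j{j+1}$ is linked. This increasing event has probability at least $c_0^3$ and depends only on the bonds in $\bx{i-1}{i+2}j{j+2}$. When it occurs, let $z(i,j)$ be the site at time $(j+1)n$ on the leftmost of these vertical crossings. By Lemma~\ref{lem:link},
\begin{align}\label{eq:chain}
z(i,j)\to z(i\pm1,j+1)\qquad\text{if $(i,j)$ and $(i\pm1,j+1)$ are both good}.
\end{align}

Call $(i,j)$ \emph{shielded} if none of the following exists:
\begin{itemize}
\item a vertical crossing of $\bx{i-1}{i+2}{j-1}j$;
\item a left-to-right crossing of $\bx{i-1}i{j-1}{j+1}$;
\item a right-to-left crossing of $\bx{i+1}{i+2}{j-1}{j+1}$.
\end{itemize}
This decreasing event has probability at least $c_0^3$ and depends only on the bonds in $\bx{i-1}{i+2}{j-1}{j+1}$. When it occurs, no occupied path that starts outside this box reaches the cell $\bx i{i+1}j{j+1}$. Indeed, the path last enters the box through the bottom or a side, and would then contain one of the three forbidden crossings. The same is true of the path drawn as a polygonal line, since such a line can meet a cell only if one of its sites lies in the cell.

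\paragraph{\it Step 1: the event.}
Let $E$ be the event that the pairs
\begin{align}\label{eq:good}
(k,k),\ (k-8,k+8)\quad(0\le k\le40),&&(-k,k),\ (40-k,40+k)\quad(0\le k\le8)
\end{align}
are all good, and that the pairs
\begin{align}\label{eq:shield}
(k,k+8)\quad(0\le k\le31),&&(\pm15,j)\quad(0\le j\le7),&&(17,j)\quad(40\le j\le48)
\end{align}
are all shielded. The pairs in \eqref{eq:good} form two paths from $(0,0)$ to $(32,48)$, one through $(40,40)$ and one through $(-8,8)$.

Each pair in \eqref{eq:good} differs from each pair in \eqref{eq:shield} by at least $4$ in some coordinate. To check this for the first family in \eqref{eq:shield}, note that a pair $(i,j)$ in \eqref{eq:good} has $j-i\in\{0,16\}$ or $j+i\in\{0,80\}$, while that family has $j-i=8$ and $8\le j+i\le70$. For the other two families, note that a pair in \eqref{eq:good} has $|i|\le10$ when $j\le10$, and $i\ge21$ when $j\ge37$.

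It follows that the boxes that determine the good events are disjoint from those that determine the shielded events. Independence and two applications of the Harris inequality give $\mP(E)\ge c$.

\paragraph{\it Step 2: finding a fork.}
Suppose that $E$ occurs. Let $z_0=z(0,0)$ and $z_1=z(32,48)$, which lie at times $n$ and $49n$. Every occupied path from $z_0$ avoids all the shielded cells. In particular, it avoids the straight segment $I$ from $(0,8n)$ to $(32w,40n)$, which is covered by the cells of the first family in \eqref{eq:shield}.

Consider the sites $z$ with $t_z\ge8n$ and $z_0\to z\to z_1$. Say that such a site has \emph{type L} if some occupied path from $z_0$ to $z$ is at a negative position at time $8n$. Define \emph{type R} in the same way with a positive position. Each of these sites has at least one type. A site with $t_z\le40n$ has only one, because a path from $z_0$ stays on one side of $I$ between times $8n$ and $40n$. The site $z_1$ has both types, because by \eqref{eq:chain} it is reached from $z_0$ through $z(-7,7)$ and also through $z(7,7)$.

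Let $v$ be a site of both types with the earliest possible time. Then $40n<t_v\le49n$. By the choice of $v$, two paths that realize its two types arrive through different parents. So both bonds into $v$ are occupied, one parent has type L only, and the other has type R only. By Lemma~\ref{lem:fork}, there is a fork $u$ of $v$ with $z_0\to u$. If $t_u\ge8n$, then $u$ would have a type, and both parents would inherit it. Hence $n\le t_u<8n$.

A path from $z_0$ to $u$ avoids the cells of the second family in \eqref{eq:shield}, so $|x_u|<15w$. A path from $z_0$ through $v$ to $z_1$ avoids the cells of the third family and ends to their right, so $x_v>18w$. Therefore
\begin{align}\label{eq:uv}
x_v-x_u\ge w,&&32n\le t_v-t_u\le48n.
\end{align}
Finally, the vertical crossing through $z_0$ starts at time $0$, and the one through $z_1$ ends at time $50n$. So an occupied path of length $n$ ends at $u$, and an occupied path of length $n$ starts at $v$.

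\paragraph{\it Step 3: counting.}
Fix $u$ and $v$, and consider the following three events: an occupied path of length $n$ ends at $u$; the site $u$ is a fork of $v$ and both bonds into $v$ are occupied; an occupied path of length $n$ starts at $v$. They depend on disjoint time intervals, and their probabilities are at most $\theta$, $\sigma(v-u)$ and $\theta$. Step 2 leaves at most $Cnw$ choices for $u$. By \eqref{eq:uv} and a union bound,
\begin{align}
c\le\mP(E)\le Cnw\,\theta^2\sum_{x\ge w}\ \sum_{t=32n}^{48n}\sigma(x,t).
\end{align}
This completes the proof of Proposition~\ref{prop:crit}. \qed

\section{Proof of Proposition~\ref{prop:rho}}\label{s:rho}
Let $p=\pc$, write $\chi=\chi(m)$, and let $n_0$ be a large even constant. By \eqref{eq:convex} and Lemma~\ref{lem:scale},
\begin{align}\label{eq:incr}
c\le w_{n'}\theta_{n'}^2\le Cw\theta^2\qquad(n_0\le n'\le n,\ n'\text{ even}).
\end{align}

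\subsection{Upper bound}
By Lemma~\ref{lem:scale}, $\sum_{t>T}Z(t)m^t\le m^{T/2}\chi(\sqrt m)\le Cm^{T/2}\chi$. So we can fix a constant $j$ such that $T=jn$ satisfies
\begin{align}\label{eq:T}
\sum_{t\le T}Z(t)m^t\ge\frac34\chi.
\end{align}
For integers $y\ge0$, let $g(y)$ be the probability that $o\to(x,t)$ for some $|x|\ge y$ and $t\le T$. We claim that
\begin{align}\label{eq:g}
g(y)\le\begin{cases}
C\theta\sqrt{w/y}&(1\le y\le w),\\
2\theta(1-c_0^{2j})^{\lfloor y/w\rfloor-1}&(y\ge w).
\end{cases}
\end{align}
The second bound follows from \eqref{eq:Hj}, as in the proof of Proposition~\ref{prop:crit}(ii). The first is immediate from \eqref{eq:incr} if $y<w_{n_0}$. Otherwise, let $n'$ be the largest even integer in $[n_0,n]$ with $w_{n'}\le y$. Then either $n'=n$ and $y=w$, or $w_{n'+2}>y$. In both cases $w_{n'}\ge cy$, by Lemma~\ref{lem:scale}. So \eqref{eq:incr} gives $g(y)^2\le\theta_{n'}^2\le Cw\theta^2/y$, which proves the claim. Summing, and using $w\theta\ge w\theta^2\ge c$ for the term $y=0$, we obtain $\sum_{y\ge0}g(y)\le Cw\theta$.

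Next, let $t\le T$ and suppose that $o$ is connected to both $(x,t)$ and $(x',t)$. Choose a path to each. One of the two endpoints is at horizontal distance at least $|x-x'|/2$ from the last common site. The branch leading from that site to this endpoint shares no bond with the other path. By the BK inequality \cite{BK} and time reversal,
\begin{align}
\mP(x,x'\in\cC_t)\le\big(\varphi(x,t)+\varphi(x',t)\big)\,g\big(|x-x'|/2\big).
\end{align}
Hence $\mE|\cC_t|^2\le Cw\theta Z(t)$. Put $X=\sum_{t\le T}|\cC_t|^2$ and $Y=\sum_{t\le T}|\cC_t|$. Since $m^T\ge c$ and $\chi\asymp nw\theta^2$,
\begin{align}
\mE X\le Cw\theta\chi,&&\mE Y^2\le(T+1)\,\mE X\le C\chi^2/\theta.
\end{align}

For an integer $k\ge1$, let $B_k$ be the event that $X>kw\chi$ or that $o\to(x,t)$ for some $|x|\ge kw$ and $t\le T$. By Markov's inequality and \eqref{eq:g}, $\mP(B_k)\le C\theta/k$. The Cauchy--Schwarz inequality gives $\mE[Y;B_k]\le C\chi/\sqrt k$, which is at most $\chi/4$ for a large constant $k$. Off $B_k$ we have $\cC_t^{kw}=\cC_t$ for all $t\le T$. By \eqref{eq:T}, condition \eqref{eq:rho} therefore holds with $\rho=kw$. Thus $\rho(m)\le kw$.

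\subsection{Lower bound}
Let $n'\in[n_0,n]$ be even, and write $w'=w_{n'}$ and $\theta'=\theta_{n'}$. Let $i\ge2$ and $t\ge in'$. Consider an occupied path from $o$ to $(x,t)$ inside the strip $|y|\le w'$. Its first $n'$ steps and its last $n'$ steps each realize an event of probability at most $\theta'$. In between, it crosses $i-2$ consecutive boxes of width $3w'$ and height $n'$ vertically. These events are independent, so $\mP(x\in\cC_t^{w'})\le\theta'^2(1-c_0)^{i-2}$ by \eqref{eq:box}. Lemma~\ref{lem:scale} and \eqref{eq:incr} now give
\begin{align}
\sum_{t\ge0}\mE|\cC_t^{w'}|\le\sum_{t<2n'}Z(t)+Cn'w'\theta'^2\le Cn'w'\theta'^2\le C\frac{n'}n\chi.
\end{align}
If $n'/n$ is close to a small enough constant, the right side is less than $\chi/2$. Then \eqref{eq:rho} fails for every $\rho\le w'$, so $\rho(m)>w'\ge cw$ by Lemma~\ref{lem:scale}. \qed

\section{Proof of Proposition~\ref{prop:tail}}\label{s:lr}
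We return to long-range models on $\mZ^d$ and write $J=|x|^{-d-\alpha}$. If $|x|\ge4b\vee2\ell$, then by \eqref{eq:tail} each bond from the strip $\{|y|\le b\}$ to the strip $\{|y-x|\le b\}$ is occupied with probability between $c_1J$ and $C_1J$, where $c_1\le1$ and $C_1$ are constants. We also use the map
\begin{align}\label{eq:reflect}
(y,s)\mapsto(x-y,n-s).
\end{align}
After the direction of every bond is reversed, this map preserves the law of the configuration. It exchanges the two strips, and it exchanges $o$ and $(x,n)$.

\subsection{Proof of Proposition~\ref{prop:tail}(i)}
Take $b=\rho$, and let $T$ be as in \eqref{eq:rho}. For $0\le s\le T$, let $N_s=|\cC_s^\rho|$, and let $N'_s$ be the number of sites at time $n-s$ that are connected to $(x,n)$ inside the strip $\{|y-x|\le\rho\}$. Put $N_s=N'_s=0$ for $s>T$. By \eqref{eq:reflect} and the disjointness of the strips, $(N'_s)$ is an independent copy of $(N_s)$.

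Condition on the bonds inside the two strips. There are then
\begin{align}
W=\sum_{s=0}^{n-1}N_sN'_{n-1-s}
\end{align}
bonds from one strip to the other, any one of which connects $o$ to $(x,n)$ if it is occupied. Hence $\varphi_p(x,n)\ge\mE_p[1-e^{-c_1JW}]$.

If $\sum_sN_s^2$ and $\sum_s(N'_s)^2$ are both at most $\rho^d\chi$, then $W\le\rho^d\chi$ by the Cauchy--Schwarz inequality. For $|x|\ge R_1$ this gives $c_1JW\le1$, so that $1-e^{-c_1JW}\ge\frac12c_1JW$. Writing $\bar N_s=\mE_p[N_s;\sum_tN_t^2\le\rho^d\chi]$, we obtain
\begin{align}
\varphi_p(x,n)\ge\frac{c_1J}2\sum_{s=0}^{n-1}\bar N_s\bar N_{n-1-s}.
\end{align}
Multiply by $m^n$ and sum over $n$. Since $\sum_s\bar N_sm^s\ge\chi/2$ by \eqref{eq:rho}, we find $G(x)\ge c_1Jm\chi^2/8$. \qed

\subsection{Proof of Proposition~\ref{prop:tail}(ii)}
Take $b=4^{1/r}R$, and let $S=\{(y,s):|y|\le b,\ 1\le s+1\le4\chi\}$. By Markov's inequality, the sites with $|y|>b$ contribute at most $\chi/4$ to $\chi$. Submultiplicativity gives $(s+1)Z_p(s)\le\sum_{t=0}^sZ_p(t)Z_p(s-t)$, and so $\sum_s(s+1)Z_p(s)m^s\le\chi^2$. Hence the sites with $s+1>4\chi$ also contribute at most $\chi/4$, and
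\begin{align}\label{eq:S}
\sum_{(y,s)\in S}\varphi_p(y,s)m^s\ge\frac\chi2.
\end{align}

Call a bond from $\{|y|\le b\}$ to $\{|y-x|\le b\}$ a \emph{bridge}. At most $(3b)^d$ bridges start from any one site. By taking the constant in $R_2$ large, we may assume that
\begin{align}\label{eq:few}
8\chi(3b)^{2d}C_1J\le\frac12.
\end{align}
Let $\varphi'(y,s)$ be the probability that $o\to(y,s)$ without using a bridge. A union bound over the bridge used gives
\begin{align}
\sum_{y,s}\big(\varphi_p(y,s)-\varphi'(y,s)\big)m^s\le\chi^2(3b)^dC_1J\le\frac\chi4.
\end{align}
Together with \eqref{eq:S}, this shows that $\sum_{(y,s)\in S}\varphi'(y,s)m^s\ge\chi/4$.

For $(y,s),(y',s')\in S$, let $n=s+s'+1\le8\chi$, and consider the following three events:
\begin{itemize}
\item $o\to(y,s)$ without using a bridge;
\item $((y,s),(x-y',s+1))$ is the only occupied bridge between times $0$ and $n$;
\item $(x-y',s+1)\to(x,n)$ without using a bridge.
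\end{itemize}
They depend on disjoint sets of bonds. The first has probability $\varphi'(y,s)$. The second has probability at least $c_1J/2$, by \eqref{eq:few}. The third has probability $\varphi'(y',s')$, because \eqref{eq:reflect} maps bridges to bridges.

The three events together imply $o\to(x,n)$. For a given $n$, different choices of $(y,s)$ and $(y',s')$ specify different bridges, and hence disjoint events. Therefore
\begin{align}
G(x)\ge\frac{c_1Jm}2\bigg(\sum_{(y,s)\in S}\varphi'(y,s)m^s\bigg)^2\ge\frac{c_1Jm}{32}\chi^2.
\end{align}
This completes the proof of Proposition~\ref{prop:tail}. \qed

\appendix
\section{The box-crossing property with even side lengths}\label{a:box}
Theorem~1.3 of \cite{DTT} states that, for the critical nearest-neighbor model, there are $c>0$ and integers $\bar w_n$ such that, for all large $n$,
\begin{align}\label{eq:DTT}
c\le H(3\bar w_n,n)\le H(\bar w_n,3n)\le1-c,&&c\le V(\bar w_n,3n)\le V(3\bar w_n,n)\le1-c.
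\end{align}
Since $\pc<2$, the lower bound on $V$ forces $\bar w_n\to\infty$. We deduce \eqref{eq:box}, in which the side lengths are even.

For large even $n$, let $n'=n-4$ and $\bar w=\bar w_{n'}$, and let $w=w_n$ be the even element of $\{\bar w,\bar w+1\}$. A crossing can be extended by a prescribed sequence of bonds outside its box. So
\begin{align}
H(3w,n)\ge(\pc/2)^3H(3\bar w,n'),&&V(w,3n)\ge(\pc/2)^{12}V(\bar w,3n').
\end{align}
The first of these also shows that $3w\le n$. By inclusion, $H(w,2n)\le H(\bar w,3n')$.

Finally, up to time $n'$, a vertical crossing of $[0,3w]\times[0,n]$ does at least one of four things. It stays in the strip $[0,3\bar w]$, or stays in $[4,3\bar w+4]$, or crosses $[4,\bar w+4]$ from left to right, or crosses $[\bar w,2\bar w]$ from right to left. By \eqref{eq:DTT} and the symmetries of $\mL$, each of the four corresponding crossing events has probability at most $1-c$. The Harris inequality gives $V(3w,n)\le1-c^4$. This proves \eqref{eq:box}. \qed

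\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and D.J. Barsky. Sharpness of the phase transition in percolation models. \emph{Commun. Math. Phys.} \textbf{108} (1987): 489--526.

\bibitem{AN} M. Aizenman and C.M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} \textbf{36} (1984): 107--143.

\bibitem{BB} J. B\"aumler and N. Berger. Isoperimetric lower bounds for critical exponents for long-range percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{60} (2024): 721--730.

\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} \textbf{22} (1985): 556--569.

\bibitem{CS1} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for long-range oriented percolation. I. \emph{Probab. Theory Relat. Fields} \textbf{142} (2008): 151--188.

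\bibitem{CS2} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for long-range oriented percolation. II: Spatial correlation. \emph{Probab. Theory Relat. Fields} \textbf{145} (2009): 435--458.

\bibitem{DTT} H. Duminil-Copin, V. Tassion and A. Teixeira. The box-crossing property for critical two-dimensional oriented percolation. \emph{Probab. Theory Relat. Fields} \textbf{171} (2018): 685--708. arXiv:1610.10018.

\bibitem{D84} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} \textbf{12} (1984): 999--1040.

\bibitem{DT} R. Durrett and N.I. Tanaka. Scaling inequalities for oriented percolation. \emph{J. Stat. Phys.} \textbf{55} (1989): 981--995.

\bibitem{FMN} M.E. Fisher, S.-K. Ma and B.G. Nickel. Critical exponents for long-range interactions. \emph{Phys. Rev. Lett.} \textbf{29} (1972): 917--920.

\bibitem{HH} H. Hinrichsen and M. Howard. A model for anomalous directed percolation. \emph{Eur. Phys. J. B} \textbf{7} (1999): 635--643.

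\bibitem{H22} T. Hutchcroft. Sharp hierarchical upper bounds on the critical two-point function for long-range percolation on $\mZ^d$. \emph{J. Math. Phys.} \textbf{63} (2022): 113301.

\bibitem{H25} T. Hutchcroft. Critical long-range percolation II: Low effective dimension. Preprint (2025), arXiv:2508.18808.

\bibitem{JOWH} H.K. Janssen, K. Oerding, F. van Wijland and H.J. Hilhorst. L\'evy-flight spreading of epidemic processes leading to percolating clusters. \emph{Eur. Phys. J. B} \textbf{7} (1999): 137--145.

\bibitem{JS} H.K. Janssen and O. Stenull. Field theory of directed percolation with long-range spreading. \emph{Phys. Rev. E} \textbf{78} (2008): 061117.

\bibitem{LCFD} Z. Li, K. Chen, Z. Fan and Y. Deng. The $6-\epsilon$ expansion for long-range Lee--Yang and percolation criticality. Preprint (2026), arXiv:2608.15120.

\bibitem{OnSak} On Sak's criterion for statistical models with long-range interaction. Preprint (2025), arXiv:2512.04805.

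\bibitem{Sak} J. Sak. Recursion relations and fixed points for ferromagnets with long-range interactions. \emph{Phys. Rev. B} \textbf{8} (1973): 281--285.

\bibitem{S02} A. Sakai. Hyperscaling inequalities for the contact process and oriented percolation. \emph{J. Stat. Phys.} \textbf{106} (2002): 201--211.
\end{thebibliography}

\end{document}
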